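# The Łojasiewicz exponent is not a topological invariant, and other limits of numerical equisingularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer three questions of equisingularity theory in the negative. First, the Łojasiewicz exponent can jump, by an arbitrarily large factor, in a topologically trivial family of isolated hypersurface singularities. This disproves Teissier's conjecture of 1977. Second, such a family need not have a uniform Milnor radius, in any system of coordinates. Both results hold in $\mathbb C^n$ for every $n\ge3$, which is optimal. Third, for normal Cohen–Macaulay isolated singularities of any dimension $d\ge3$, no invariants of the members of a family can characterize Thom's condition $A_f$, Whitney equisingularity, or topological triviality. This disproves a conjecture of Gaffney and Kleiman.

## 1. Introduction

The numerical approach to equisingularity tries to control a family by invariants of its members. Its main tool is the principle of specialization of integral dependence, proved for ideals by Teissier [T1] and for modules by Gaffney and Kleiman [GK]. Two questions drive the subject. How much geometry does the constancy of the Milnor number control? Can every family of isolated singularities be controlled by invariants of its members?

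Let $f_t:(\mathbb C^n,0)\to(\mathbb C,0)$ be a holomorphic family of isolated singularities with constant Milnor number $\mu$. Then:

- the family satisfies Thom's condition $A_f$ [LS];
- its topological type is constant, by [LR] for $n\ne3$ and by the recent preprint [O] for $n=3$;
- its multiplicity is constant [FP].

Our first two theorems show that two further expected properties fail. We call a family *topologically right trivial* if $f_t\circ h_t=f_0$ for a continuous family of germs of homeomorphisms $h_t$ of $(\mathbb C^n,0)$.

### 1.1. The Łojasiewicz exponent

The Łojasiewicz exponent $\mathcal L(f)$ is the least $\theta$ such that $|\nabla f(X)|\ge c|X|^\theta$ near $0$ for some $c>0$. Equivalently, $\mathfrak m^a$ is integrally dependent on $J(f)^b$ if and only if $a/b\ge\mathcal L(f)$, where $J(f)$ is the Jacobian ideal [LT]. The order of topological determinacy of $f$ is $\lfloor\mathcal L(f)\rfloor+1$; see [T2].

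In a $\mu$-constant family integral dependence specializes, so $\mathcal L(f_0)\le\mathcal L(f_t)$ [T2, P]. Teissier asked whether equality holds [T2, Question, p. 278]. The affirmative statement is known as *Teissier's conjecture* [P, Remark 2.6]. It has been proved for:

- plane curves and $\mu^*$-constant families [T2];
- deformations of quasihomogeneous and semiquasihomogeneous germs [KOP, Br, Ab];
- Newton non-degenerate families of surfaces [BKO].

**Theorem 1.** *Let $n\ge3$, $p\ge2$ and $D=2p(p+1)$. There is a polynomial family $f_t$ of isolated singularities in $\mathbb C^n$ that is $\mu$-constant and topologically right trivial, and satisfies*
$$\mathcal L(f_0)=D-1,\qquad \mathcal L(f_t)=pD-1\quad\text{for all small }t\ne0 .$$

Hence neither the Łojasiewicz exponent nor the order of topological determinacy is a topological invariant, even for surfaces. The first example is
$$f_t=(xyz-tz^2)^2+(z^2-y^3)^2+(x^2-t^2y)^6-y^{12},$$
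for which $\mathcal L(f_0)=11$ and $\mathcal L(f_t)=23$.

### 1.2. The Milnor radius

A number $\varepsilon>0$ is a *Milnor radius* of $f$ if $f^{-1}(0)\setminus\{0\}$ is smooth in the closed $\varepsilon$-ball and transverse to every sphere about $0$ of radius at most $\varepsilon$.

Oka and O'Shea showed that a family with a uniform radius is $\mu$-constant [Ok, OS]. Uniform radii are known to exist for Whitney equisingular families and under quasihomogeneity or Newton non-degeneracy hypotheses; see [Be, Ng]. Whether every $\mu$-constant family has one has remained open. Fernández de Bobadilla and Pełka single this question out as the obstacle to comparing the symplectic Milnor fibrations of the members directly [FP, §1.1].

Write $\mathbb B(r)$ for the open ball of radius $r$ about $0$.

**Theorem 2.** *For every $n\ge3$ there is a polynomial family $f_t$ of isolated singularities in $\mathbb C^n$, $\mu$-constant and topologically right trivial, with the following property. Put $V_t=f_t^{-1}(0)$. There is $K>0$ such that, for all small $\tau>0$, the map*
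$$H_{n-2}\big(V_{-\tau}\cap\mathbb B(K\tau^3);\mathbb Z/2\big)\longrightarrow H_{n-2}\big(V_{-\tau}\cap\mathbb B(\tau^2/8);\mathbb Z/2\big)$$
*is nonzero.*

*Consequently the family has no uniform Milnor radius. This remains true if the distance $|X|$ is replaced by any functions $r_t(X)$ that are smooth off $0$ and comparable to $|X|$ uniformly in $t$.*

In particular, no change of coordinates or of Riemannian metric produces a uniform radius. The theorem also refutes the equivalence between constant $\mu$ and a uniform radius announced in arXiv:1411.7609.

For $n\le2$, constant $\mu$ implies Whitney equisingularity. So the bound $n\ge3$ in Theorems 1 and 2 is sharp.

### 1.3. Memberwise criteria

For isolated complete intersection singularities, $A_f$, $W_f$ and Whitney equisingularity are characterized by Buchsbaum–Rim multiplicities of the members [G, GK, GM]. These criteria also detect whether the singular point splits; see [GK, Theorem 6.4].

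Gaffney and Kleiman conjectured that, "once the theory of multiplicity has been extended to cover modules of infinite colength, then the independence of the multiplicity of the augmented Jacobian module will always be equivalent to $A_f$" [GK, Introduction]. The main later extensions treat determinantal singularities [NOT, GR], or use restricted local volumes attached to a component of the versal deformation [R]. Trotman had observed that Whitney's condition (a) has no memberwise characterization; see [GK, Example 4.3]. We show that the stronger conditions have none either.

Here a *family* is a germ $(\mathcal X,0)\subset\mathbb C^m\times\mathbb C$, flat over the last coordinate $t$ and containing $Y=0\times\mathbb C$, together with a function $f$ vanishing on $Y$. Its *members* are the germs $(X_t,f_t)$ at $0$. Let $\Sigma$ be the set of points where $X_t$ is singular or $f_t$ is not a submersion. Two families *have the same members* if, for every small $t$, their members over $t$ are analytically isomorphic as spaces with a function.

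**Theorem 3.** *Let $d\ge3$. Among families of normal Cohen–Macaulay isolated singularities of dimension $d$, there exist:*

1. *two families with the same members, both with $\Sigma=\operatorname{Sing}\mathcal X=Y$, such that $(\mathcal X\setminus Y,Y)$ satisfies $A_f$ at $0$ for one and not for the other;*
2. *two families with the same members, such that the first has $\Sigma=Y$ and satisfies $W_f$ and the Whitney conditions, while the second is not topologically trivial.*

Part 1 disproves the Gaffney–Kleiman conjecture, however the multiplicity of a member is defined. In part 2 the singular point of the second family splits. We do not decide whether the Whitney conditions are memberwise among families already known to be smooth off $Y$.

### 1.4. The idea and its sources

For Theorems 1 and 2 we construct a function that is singular along the curve
$$s\longmapsto(ts+es^2,\ s^p,\ s^{p+1}),\qquad e\in\{0,1\},$$
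and then add a term of high order to isolate the singularity. After a weighted blowup the family is analytically trivial near this curve. Euclidean distance, however, sees the curve change. For $e=0$ its multiplicity drops from $p$ to $1$ when $t\ne0$. For $e=1$ and $p=3$, it leaves the origin and returns very close to it at $s=-t$.

Equisingular curves of varying multiplicity go back to an example of Henry (see [BG]). They occur as critical sets of non-isolated singularities in [F]. Adding a term of high order is the Lê–Yomdin construction, whose weighted form is studied in [AFLM]. Our trivializing vector field is a weighted version of Kuo's.

Theorem 3 combines Trotman's reparametrization trick with the dual defect of the variety of rank one matrices, a feature also used in [GR, R]. The charts in its proof are those of the Tjurina transform; compare [FZ].

## 2. The hypersurface families

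We write $u\lesssim v$ if $u\le Kv$ for a constant $K$, and $u\asymp v$ if $u\lesssim v\lesssim u$. In this section all constants are independent of $t$.

Fix $p\ge2$ and $e\in\{0,1\}$, and put $N=p(p+1)$ and $D=2N$. Define
$$A=xyz^{p-1}-tz^p-ey^pz,\qquad B=z^p-y^{p+1},\qquad C=\prod_{s^p=y}(x-ts-es^2).$$
The product is symmetric in the roots of $s^p=y$, so $C$ is a polynomial in $x,y,t$. For $e=0$ it is $x^p-t^py$. Our family is
$$f_t=A^2+B^2+C^{2p+2}-y^D. \tag{1}$$

Give $X=(X_1,X_2,X_3)=(x,y,z)$ the weights $(\omega_1,\omega_2,\omega_3)=(1,p,p+1)$, and give $t$ weight $0$. Write $\lambda\cdot X$ for the corresponding action of $\mathbb C^*$. Every monomial of $f_t$ has weight at least $D$. The part of $f_0$ of weight $D$ is
$$g=A_0^2+B^2+x^D,\qquad A_0=xyz^{p-1}.$$
We record that
$$\begin{aligned}
x\,\partial_xg&=2A_0^2+Dx^D,\\
y\,\partial_yg&=2A_0^2-2(p+1)y^{p+1}B,\\
z\,\partial_zg&=2(p-1)A_0^2+2pz^pB.
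\end{aligned}\tag{2}$$

**Lemma 4.** *The critical set of $g$ is the curve $\Gamma=\{x=B=0\}=\{(0,s^p,s^{p+1})\}$.*

*Proof.* Clearly $\Gamma$ is critical. At a critical point with $x=0$ we have $y^pB=z^{p-1}B=0$, and hence $B=0$.

Suppose there is a critical point with $x\ne0$. By (2), $A_0^2=-Nx^D\ne0$. Using the $\mathbb C^*$-action, assume $|A_0|=1$. Then $|x|<1$. The other two equations give
$$y^{p+1}B=\frac{A_0^2}{p+1},\qquad z^pB=-\frac{p-1}{p}A_0^2 .$$
Subtracting, we get $B^2=-\kappa A_0^2$ with $\kappa=\frac1{p+1}+\frac{p-1}p<1$. So $|B|=\sqrt\kappa>\kappa$, and $|B|$ exceeds both $\frac1{p+1}$ and $\frac{p-1}p$. Therefore $|y|<1$ and $|z|<1$. This contradicts $|xyz^{p-1}|=1$. ∎

### A normal form near $\Gamma$

Consider the chart
$$\sigma(s,a,b)=(sa,\ s^p,\ s^{p+1}b).$$
For small $\delta>0$, it maps $\{s\ne0,\ |a|<\delta,\ |b-1|<\delta\}$ biholomorphically onto an open $\mathbb C^*$-invariant neighborhood $\Omega$ of $\Gamma\setminus\{0\}$. Indeed, its Jacobian is nonzero for $s\ne0$. It is injective because replacing $s$ by $\zeta s$, with $\zeta^p=1$, replaces $b$ by $\zeta^{-1}b$.

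We have $A\circ\sigma=s^N\alpha$, $B\circ\sigma=s^N\beta$ and $C\circ\sigma=s^p\gamma$, where
$$\alpha=ab^{p-1}-tb^p-esb,\qquad\beta=b^p-1,\qquad\gamma=\prod_{\zeta^p=1}(a-\zeta t-e\zeta^2s).$$
The functions $(\alpha,\beta,s,t)$ are local coordinates at $(a,b,s,t)=(0,1,0,0)$. The locus $\alpha=\beta=0$ is $\{a=t+es,\ b=1\}$, and $\gamma$ vanishes on it. Hence $\gamma$ lies in the ideal $(\alpha,\beta)$, and
$$G:=\alpha^2+\beta^2+\gamma^{2p+2}=(1+q_1)\alpha^2+2q_2\alpha\beta+(1+q_3)\beta^2,\qquad q_i\in(\alpha,\beta).$$

Completing the square gives holomorphic coordinates $(\xi,\eta,s,t)$ with $G=\xi^2+\eta^2$, and with $\xi\equiv\alpha$ and $\eta\equiv\beta$ modulo $(\alpha,\beta)^2$. Thus
$$F:=f_t\circ\sigma=s^D(\xi^2+\eta^2)-s^{pD}, \tag{3}$$
$$a=t+es+\xi+O\big(|(\xi,\eta,s,t)|^2\big). \tag{4}$$

Fix $\delta<1$ so small that these coordinates are defined near the closed polydisc $|a|,|b-1|,|s|,|t|\le\delta$, and that $|2b^{2p-2}+Da^{D-2}|\ge1$ there.

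### Topological triviality

Define a weighted norm and a weighted gradient by
$$\rho=\big(|x|^{2N}+|y|^{2p+2}+|z|^{2p}\big)^{1/(2N)},\qquad \|df_t\|^2=\sum_i\rho^{2\omega_i}|\partial_if_t|^2 .$$
Then $\rho(\lambda\cdot X)=|\lambda|\rho(X)$. For $\rho\le1$,
$$|X|\lesssim\rho,\qquad \|df_t\|\le\rho\,|\nabla f_t|. \tag{5}$$

**Lemma 5.** *For all small $X\ne0$ and $t$,*
$$\|df_t\|\gtrsim\rho^{pD}\qquad\text{and}\qquad|\partial_tf_t|\lesssim\|df_t\|.$$
*Outside $\Omega$ we even have $\|df_t\|\gtrsim\rho^D$.*

*Proof.* Suppose $X\notin\Omega$. Write $X=\lambda\cdot X'$, with $\lambda=\rho(X)$ and $X'$ in the compact set $\{\rho=1\}\setminus\Omega$. By Lemma 4, $\nabla g$ does not vanish on this set. The function $\lambda^{-D}f_t(\lambda\cdot X')$ is a polynomial in $(X',\lambda,t)$, equal to $g(X')$ at $\lambda=t=0$. Hence $\|df_t\|\gtrsim\rho^D$ and $|\partial_tf_t|\lesssim\rho^D$.

On $\Omega$ we have $\rho\asymp|s|$. Differentiating in the coordinates $(s,a,b,t)$ gives
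$$F_a=s\,\partial_xf_t,\qquad F_b=s^{p+1}\partial_zf_t,\qquad sF_s=aF_a+ps^p\partial_yf_t+(p+1)bF_b. \tag{6}$$
So $\|df_t\|\asymp|F_a|+|F_b|+|sF_s|$.

Put $r=|\xi|+|\eta|$. Since $\partial(\xi,\eta)/\partial(a,b)$ is invertible, (3) gives
$$|F_a|+|F_b|\asymp|s|^Dr,\qquad|\partial_tF|\lesssim|s|^Dr,\qquad sF_s=-pD\,s^{pD}+O(|s|^Dr).$$
Therefore $\|df_t\|\asymp|s|^Dr+|s|^{pD}$, and both inequalities follow. ∎

**Proposition 6.** *The family (1) has isolated singularities, is $\mu$-constant, and is topologically right trivial.*

*Proof.* By Lemma 5, the origin is the only critical point of $f_t$ in a ball independent of $t$. The sum of the Milnor numbers of the critical points in that ball is independent of small $t$. So $\mu(f_t)=\mu(f_0)$.

For $X\ne0$, define a smooth vector field $v(X,t)$ by
$$v_i=-\,\partial_tf_t\;\frac{\rho^{2\omega_i}\,\overline{\partial_if_t}}{\|df_t\|^2}.$$
Then $\sum_i v_i\,\partial_if_t=-\partial_tf_t$, and Lemma 5 gives $|v_i|\lesssim\rho^{\omega_i}$. Consider the differential equation
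$$X'(\theta)=t\,v(X(\theta),\theta t),\qquad 0\le\theta\le1 .$$
Along a solution, $f_{\theta t}(X(\theta))$ is constant. By homogeneity $|\partial\rho/\partial X_i|\lesssim\rho^{1-\omega_i}$, so
$$\Big|\frac{d}{d\theta}\log\rho(X(\theta))\Big|\lesssim|t|.$$
Hence solutions with small nonzero initial value exist on $[0,1]$ and satisfy $\rho(X(\theta))\asymp\rho(X(0))$.

Set $h_t(X(0))=X(1)$ and $h_t(0)=0$. The last estimate shows that $h_t(X)$ is continuous in $(X,t)$, including at $X=0$. The backward flow gives a continuous inverse, and $f_t\circ h_t=f_0$. ∎

For $n>3$ we replace $f_t$ by $f_t+w_1^2+\dots+w_{n-3}^2$. This preserves the Milnor number and topological right triviality. It also preserves $\mathcal L$, because the squared norm of the new gradient is $|\nabla f_t|^2+4|w|^2$ and $\mathcal L(f_t)\ge1$.

## 3. Proof of Theorem 1

Take $e=0$. By Section 2, it remains to compute the exponents for $n=3$.

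**The special member.** Here $f_0=g-y^D$. On the $x$-axis, $\nabla f_0=(Dx^{D-1},0,0)$. So $\mathcal L(f_0)\ge D-1$.

Outside $\Omega$, Lemma 5 and (5) give $|\nabla f_0|\gtrsim\rho^{D-1}\gtrsim|X|^{D-1}$.

On $\Omega$, put
$$E=|x\,\partial_xf_0|+|y\,\partial_yf_0|+|z\,\partial_zf_0|\lesssim|X|\,|\nabla f_0|.$$
The first equation of (2) reads $x\,\partial_xf_0=s^Da^2(2b^{2p-2}+Da^{D-2})$. By the choice of $\delta$,
$$|x|^D+|A_0|^2\lesssim|s|^D|a|^2\le E.$$
The third equation of (2) now gives $|z^pB|\lesssim E$. Since $z^p=b^py^{p+1}$, also $|y^{p+1}B|\lesssim E$. Finally,
$$y\,\partial_yf_0=2A_0^2-2(p+1)y^{p+1}B-Dy^D$$
gives $|y|^D\lesssim E$.

Near the origin in $\Omega$ we have $|z|\lesssim|y|$. Thus $|X|^D\lesssim E\lesssim|X|\,|\nabla f_0|$. This proves $\mathcal L(f_0)=D-1$.

**The general member.** Fix a small $t\ne0$. Lemma 5 and (5) give $|\nabla f_t|\gtrsim|X|^{pD-1}$. We find a curve on which this order is attained.

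Since $e=0$, the function $G$ does not depend on $s$, and $F=s^DG(a,b)-s^{pD}$. Put $k=(p-1)D$. By (6), the equations $\partial_yf_t=\partial_zf_t=0$ become
$$G_b=0,\qquad aG_a-DG=-pD\,s^{k}. \tag{7}$$
At $(a,b)=(t,1)$, the function $G$ vanishes and has a nondegenerate critical point. So the map $(G_b,\ aG_a-DG)$ vanishes there, and its differential $(dG_b,\ t\,dG_a)$ is invertible.

By the inverse function theorem, (7) has a holomorphic solution $(a(s),b(s))=(t,1)+O(s^k)$. Along the curve $X(s)=\sigma(s,a(s),b(s))$ we have $|X(s)|\asymp|s|$, because $t\ne0$. Moreover,
$$\nabla f_t(X(s))=(s^{D-1}G_a,\,0,\,0)=O(s^{D-1+k})=O(s^{pD-1}).$$
Therefore $\mathcal L(f_t)=pD-1$. ∎

## 4. Proof of Theorem 2

Take $p=3$ and $e=1$, so that $N=12$ and $D=24$. Explicitly,
$$f_t=(xyz^2-tz^3-y^3z)^2+(z^3-y^4)^2+(x^3-t^3y-3txy-y^2)^8-y^{24}+\sum_{i=1}^{n-3}w_i^2 .$$
By Section 2, this family is $\mu$-constant and topologically right trivial.

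Extend the chart $\sigma$ by $w_i=s^{12}\eta_{i+1}$. Rename the old coordinate $\eta$ as $\eta_1$, and write $\eta=(\eta_1,\dots,\eta_{n-2})$. The extended chart is still injective for $s\ne0$. By (3), $V_t$ is given in it by
$$\xi^2+\eta_1^2+\dots+\eta_{n-2}^2=s^{48}. \tag{8}$$

Let $t=-\tau$, with $\tau>0$ small. We construct a cycle in the small ball and a cohomology class on the large ball that pair nontrivially.

**Step 1: the cycle.** On $[0,\tau]$ the function $(\tau-s)^2-s^{48}$ has negative derivative. It decreases from $\tau^2$ to a negative value. So, for $v\in\mathbb R^{n-2}$ with $|v|\le\tau$, there is a unique $s(v)\in[0,\tau)$ with
$$(\tau-s(v))^2-s(v)^{48}=|v|^2 .$$
It is a smooth function of $|v|^2$, and it vanishes exactly when $|v|=\tau$.

The point with coordinates
$$s=s(v),\qquad\xi=\tau-s(v),\qquad\eta=iv$$
satisfies (8). Since $\sigma$ sends $\{s=0\}$ to the origin, we obtain a continuous map
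$$\phi:\ S^{n-2}=\{|v|\le\tau\}/\{|v|=\tau\}\longrightarrow V_t .$$

On this cycle $t+s+\xi=0$, and $s,t,\xi,\eta$ are all $O(\tau)$. By (4), $a=O(\tau^2)$, so $x=sa=O(\tau^3)$. The coordinates $y=s^3$, $z=s^4b$ and $w$ are also $O(\tau^3)$. Thus the image of $\phi$ lies in $\mathbb B(K\tau^3)$, with $K$ independent of $\tau$.

**Step 2: the cohomology class.** Let $\Delta=\{s\in\mathbb C:|s-\tau|<\tau/2\}$. Over $\Delta$, use the coordinates $s$ and $Z=(\xi,\eta)/s^{24}$. They identify the part of $V_t$ in the chart with an open subset of $\Delta\times Q$, where
$$Q=\Big\{Z\in\mathbb C^{n-1}:\sum Z_i^2=1\Big\}.$$
For small $\tau$ this open subset contains $H=\Delta\times S$, where $S=Q\cap\mathbb R^{n-1}$ is the real unit sphere. So $H$ is a submanifold of real codimension $n-2$ in the smooth part of $V_t$.

The closure of $H$ is the compact set $\overline\Delta\times S$. On its boundary, $|s-\tau|=\tau/2$ and $(\xi,\eta)=O(\tau^{24})$. There (4) gives $|a|\ge\tau/4$. As $|s|\ge\tau/2$, we get $|x|\ge\tau^2/8$.

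Therefore $H\cap\mathbb B(\tau^2/8)$ is closed in $V_t\cap\mathbb B(\tau^2/8)$. Its Thom class defines an element
$$[H]\in H^{n-2}\big(V_t\cap\mathbb B(\tau^2/8);\mathbb Z/2\big),$$
which counts transverse intersections with $H$ modulo $2$.

**Step 3: the pairing.** The origin is not in $H$. For $|v|<\tau$, the point $\phi(v)$ has
$$Z=\big(\tau-s(v),\ iv\big)/s(v)^{24},$$
which is real only for $v=0$. At $v=0$ we have $\tau-s(0)=s(0)^{24}$. Hence $s(0)\in\Delta$ and $Z=(1,0,\dots,0)$. So $\phi$ meets $H$ exactly once.

At $v=0$ we have $ds=0$ and $dZ=(0,\,i\,dv)/s(0)^{24}$. The image of this differential is $i\,T_ZS$, which is a complement to $T_ZS$ in $T_ZQ$. The intersection is therefore transverse, and $\langle[H],[\phi]\rangle=1$. This proves the statement about homology.

**Step 4: the Milnor radius.** Let $r_t$ be smooth off $0$, with $c^{-1}|X|\le r_t(X)\le c|X|$ for a constant $c$ independent of $t$. For small $\tau$, the compact set
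$$W=V_t\cap\{r_t\le cK\tau^3\}$$
contains $V_t\cap\mathbb B(K\tau^3)$ and lies in $\mathbb B(\tau^2/8)$. By Step 3, $W$ is not contractible.

Suppose $r_t|_{V_t}$ had no critical point on $W\setminus\{0\}$. Then $r_t:W\setminus\{0\}\to(0,cK\tau^3]$ would be a proper submersion, hence a trivial fibration. So $W$ would be a cone, which is a contradiction.

Thus some level set of $r_t$ of height $O(\tau^3)$ is not transverse to $V_{-\tau}$. These heights tend to $0$ with $\tau$, so there is no uniform radius. ∎

## 5. Proof of Theorem 3

We recall the conditions at $0$ for a family with $\Sigma=Y$, following [GK, §§4–6].

- Whitney's condition (a) says that every limit at $0$ of tangent spaces to $\mathcal X\setminus Y$ contains $\partial_t$.
- Condition $A_f$ says the same for the tangent spaces to the level sets of $f$.
- Condition $W_f$ says that the distance from $\partial_t$ to the tangent space at $P$ of the level set of $f$ is $O(\operatorname{dist}(P,Y))$.

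Condition $A_f$ implies (a). Condition $W_f$ implies Verdier's condition (w), and hence the Whitney conditions and topological triviality [V].

We also use a standard fact [HE]. The $2\times2$ minors of a $2\times d$ holomorphic matrix on a manifold define a Cohen–Macaulay space whenever its codimension is $d-1$. A map from a Cohen–Macaulay space to a manifold is flat if its fibers have the expected dimension. A Cohen–Macaulay isolated singularity of dimension at least $2$ is normal.

### Part 1

Use coordinates $(x_0,x_1,x_2,y,u,w,w')$ on $\mathbb C^{2d-1}$, where $w,w'\in\mathbb C^{d-3}$. Put $q=y^2+u^2+\sum w_i^2$. Let $\mathcal X\subset\mathbb C^{2d-1}\times\mathbb C$ be defined by the $2\times2$ minors of
$$M=\begin{pmatrix}x_0&y+t&x_1&w_1&\cdots&w_{d-3}\\ q&x_1+u&x_2&w'_1&\cdots&w'_{d-3}\end{pmatrix},$$
and let $f=u$. The matrix vanishes only at the origin. So $\mathcal X\setminus\{0\}$ is covered by two charts.

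**Chart I.** Where the first row is nonzero, the second row is $\lambda$ times the first. Here $\mathcal X$ is an open subset of the hypersurface $\lambda x_0=q$ in the space of $(\lambda,x_0,y,u,w,t)$, with
$$x_1=\lambda(y+t)-u,\qquad x_2=\lambda x_1,\qquad w'=\lambda w .$$

**Chart II.** Where the second row is nonzero, the first row is $\nu$ times the second. Here $\mathcal X$ is an open subset of the space of $(\nu,x_2,u,w',t)$, with
$$x_1=\nu x_2,\qquad y=\nu(x_1+u)-t,\qquad w=\nu w',\qquad x_0=\nu q .$$

The charts show that $\dim\mathcal X=d+1$ and $\dim X_t=d$. So the family is flat with Cohen–Macaulay fibers.

Off the origin, $\mathcal X$ is smooth over the $(u,t)$-plane, except at the points of Chart I with $\lambda=x_0=y=w=0$. At such a point $u=0$, so these are exactly the points of $Y\setminus\{0\}$. They are singular points of $\mathcal X$. Hence $\Sigma=\operatorname{Sing}\mathcal X=Y$, and the members are normal. For every $t\ne0$, the member is the ordinary double point $\lambda x_0=y^2+u^2+\sum w_i^2$ with the function $u$.

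*The family $\mathcal X$ does not satisfy $A_f$.* For $t\ne0$, let $P_t\in X_t$ be the point with $x_0=t^2$, $y=-t$, and all other fiber coordinates zero. It lies in $\mathcal X\setminus Y$ and tends to $0$ with $t$. At $P_t$, the minor $x_0(x_1+u)-(y+t)q$ has differential
$$t^2\,(dx_1+du-dy-dt).$$
So all the spaces $T_{P_t}\mathcal X$ lie in one hyperplane, which does not contain $\partial_t$. Thus (a) fails, and so does $A_f$.

*A reparametrization satisfies $A_f$.* Let $\mathcal X'$ be the pullback of $\mathcal X$ under $t=\theta^2$. It has the same special member as $\mathcal X$. Its other members are the same ordinary double point with the same function. It too has $\Sigma=\operatorname{Sing}\mathcal X'=Y$.

Every point of $\mathcal X\setminus Y$ lies in Chart I with $|\lambda|\le1$, or in Chart II with $|\nu|\le1$. In that chart, vary $t$ and keep the other chart coordinates fixed. This gives a tangent vector $\partial_t+v$ to the level set of $u$, where respectively
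$$v=\lambda\,\partial_{x_1}+\lambda^2\partial_{x_2}\qquad\text{or}\qquad v=-\partial_y-2\nu y\,\partial_{x_0}.$$
In both cases $v$ is bounded near $0$.

At the corresponding point of $\mathcal X'$, the vector $\partial_\theta+2\theta v$ is tangent to the level set of $u$. It converges to $\partial_\theta$ as the point tends to $0$. So $\mathcal X'$ satisfies $A_f$ at $0$.

### Part 2

Let $\mathsf S$ be the space of symmetric $2\times2$ matrices, and put $U=\mathsf S\oplus\mathbb C^{d-3}$. Let $R\subset\mathbb C^2\otimes U$ be the cone of tensors of rank at most one. It is Cohen–Macaulay of dimension $d+1$ and smooth off $0$. Define a linear map
$$\pi:\mathbb C^2\otimes U\to\mathbb C^2,\qquad\pi\big(v\otimes(q,w)\big)=qv .$$

For $v\ne0$, the linear space $v\otimes U\subset R$ maps onto $\mathbb C^2$. So $\pi$ is a submersion on $R\setminus\{0\}$. Its fibers on $R$ have dimension $d-1$, and therefore $\pi|_R$ is flat.

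The group $GL_2$ acts linearly on $\mathbb C^2\otimes U$ by
$$T\cdot\big(v\otimes(q,w)\big)=(T^{\top})^{-1}v\otimes(TqT^{\top},w).$$
This action preserves $R$, and $\pi(T\cdot m)=T\pi(m)$.

In $R\times\mathbb C^2$, with coordinates $(m,u,t)$, define
$$\mathcal X=\{\pi(m)=(u^2,\ tu)\},\qquad\mathcal X'=\{\pi(m)=(u^2+tu,\ 0)\},$$
both with the function $f=u$. By base change, both are flat over the $(u,t)$-plane with Cohen–Macaulay fibers, and smooth over it where $m\ne0$. So their members are normal Cohen–Macaulay of dimension $d$, with isolated singularities. A point of a member with $m=0$ is indeed singular, since the embedding dimension there is at least $2d-1$.

*The members are the same.* For $t=0$ they are equal. For $t\ne0$, the matrix
$$T(u)=\begin{pmatrix}u/(u+t)&1\\ t/(u+t)&0\end{pmatrix}$$
is holomorphic and invertible near $u=0$. It carries $(u^2+tu,0)$ to $(u^2,tu)$. Hence $(m,u)\mapsto(T(u)\cdot m,\,u)$ is an isomorphism $(X'_t,0)\to(X_t,0)$ that preserves $f$.

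*The family $\mathcal X$ satisfies $W_f$.* On $\mathcal X$, the equation $m=0$ forces $u=0$. So $\Sigma=Y$.

At a point $P=(m,u,t)\notin Y$, write $m=v\otimes(q,w)$ with $|v|=1$. By compactness of the unit sphere, there is $q'\in\mathsf S$ with $q'v=(0,u)$ and $|q'|\lesssim|u|$, uniformly in $v$. The vector
$$\big(v\otimes(q',0),\ 0,\ 1\big)$$
is tangent at $P$ to the level set of $f$ in $\mathcal X$. Its distance from $\partial_t$ is $O(|u|)$, and $|u|\le\operatorname{dist}(P,Y)$. This is $W_f$.

*The family $\mathcal X'$ is not topologically trivial.* For $t\ne0$, the fiber $X'_t$ has two singular points, $(m,u)=(0,0)$ and $(0,-t)$. At both, $u^2+tu$ is a local coordinate on the $u$-line. So both germs are isomorphic to the cone
$$R_1=R\cap\pi^{-1}(\mathbb C\times0).$$

The map $v\otimes(q,w)\mapsto[v]$ presents $R_1\setminus\{0\}$ as the complement of the zero section in a vector bundle of rank $d-1$ over $\mathbb P^1$. So the link of $R_1$ is an $S^{2d-3}$-bundle over $S^2$. Since $d\ge3$, its second homology group is $\mathbb Z$. Hence the vertex is not a topological manifold point.

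Thus $X'_t$ has two non-manifold points, both tending to $0$ with $t$, while $X'_0$ is smooth off the origin. The family $\mathcal X'$ is therefore not topologically trivial. ∎
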